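\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.3in]{geometry}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\TT}{\mathbb T}
\newcommand{\hh}{\mathcal H}
\newcommand{\cC}{\mathcal C}
\newcommand{\cX}{\mathcal X}
\newcommand{\cG}{\mathcal G}
\newcommand{\cN}{\mathcal N}
\newcommand{\Hm}{\mathsf H}
\newcommand{\nue}{\operatorname{NUE}}
\newcommand{\nerg}{\operatorname{NE}}
\newcommand{\area}{\operatorname{area}}
\newcommand{\Leb}{\operatorname{Leb}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{theorem*}{Theorem}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[An iterated logarithm law for non-uniquely ergodic directions]{Non-uniquely ergodic directions obey a law of the iterated logarithm on almost every translation surface}
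\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that for almost every translation surface in every stratum of genus at least $2$, the Hausdorff measure of the set of non-uniquely ergodic directions in the gauge
$r^{1/2}\exp\big(A\sqrt{\log(1/r)\log\log\log(1/r)}\,\big)$
is zero if $A\le\sqrt2$ and infinite if $A>\sqrt2$.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

A \emph{translation surface} $X$ is a compact Riemann surface with a nonzero holomorphic one-form. The form defines a flat metric with cone points and, in each direction, a straight line flow that preserves area. Let $\nue(X)$ be the set of directions whose flow is not uniquely ergodic, and let $\nerg(X)\subset\nue(X)$ be the set of those for which area is not ergodic. Kerckhoff, Masur and Smillie \cite{KMS} proved that $\nue(X)$ has Lebesgue measure zero, and Masur \cite{Mhdim} that its Hausdorff dimension is at most $1/2$.

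Unit area surfaces with given cone angles form a \emph{stratum}, which carries the Masur--Veech measure. Masur and Smillie \cite{MS} showed that in genus at least $2$ the dimension is almost everywhere equal to a positive constant on each connected component. Athreya and Chaika \cite{AC} proved that this constant is $1/2$ for $\hh(2)$, and it is now known in all cases.

\begin{theorem*}[\cite{AC,CM,Wei,GF}]
For almost every $X$ in any stratum of genus at least $2$, both $\nerg(X)$ and $\nue(X)$ have Hausdorff dimension $1/2$.
\end{theorem*}

We determine the next term in the size of these sets. Let $\Hm^h$ denote Hausdorff measure with gauge function $h$. For $A\ge0$ and small $r$ put
$$h_A(r)=r^{1/2}\exp\Big(A\sqrt{\log\tfrac1r\,\log\log\log\tfrac1r}\,\Big).$$

\begin{thm}\label{thm:main}
Let $\cC$ be a connected component of a stratum of genus at least $2$. For almost every $X\in\cC$ and every arc $J$ of directions,
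$$\Hm^{h_A}(\nue(X)\cap J)=\Hm^{h_A}(\nerg(X)\cap J)=\begin{cases}0&\text{if }A\le\sqrt2,\\ \infty&\text{if }A>\sqrt2.\end{cases}$$
\end{thm}

The threshold is the same in every genus and every component. There is a corresponding statement in the stratum itself.

\begin{thm}\label{thm:stratum}
Let $\cC$ be as above, of real dimension $D$. In the gauge $r^{D-1}h_A(r)$, the set of $X\in\cC$ whose vertical flow is not uniquely ergodic has measure zero if $A\le\sqrt2$ and infinite measure if $A>\sqrt2$.
\end{thm}

\begin{rem}
After \cite{AC}, the dimension was computed by Chaika and Masur \cite{CM} for hyperelliptic components, by Wei \cite{Wei} for further components of $\hh(g-1,g-1)$, and by Gottlieb Fenves \cite{GF} for all components. Before that, Cheung \cite{Che} and Cheung, Hubert and Masur \cite{CHM} had treated double covers of tori. These are all results on dimension, where one can afford a polynomial loss at each step of a Cantor set construction. To find the constant $\sqrt2$ one can afford little more than a bounded loss per step, in the upper bound as well as the lower. The gauge has the same shape as in Makarov's theorem on harmonic measure \cite{Mak}.
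\end{rem}

The upper bounds are proved through interval exchange transformations (IETs). For an irreducible permutation $\pi$ on $d$ letters, let $\nue(\pi)$ be the set of length vectors in the unit simplex whose IET is not uniquely ergodic.

\begin{thm}\label{thm:iet}
If $\pi$ has genus at least $2$, then in the gauge $r^{d-2}h_A(r)$ the set $\nue(\pi)$ has measure zero if $A\le\sqrt2$ and infinite measure if $A>\sqrt2$.
\end{thm}

\begin{rem}
These theorems contain the three main theorems of \cite{AC} and their extensions to other strata, and the proofs do not use those results. Theorem \ref{thm:main} cannot hold for every surface, since $\nue(X)$ is countable for lattice surfaces. We do not describe the exceptional surfaces, and we do not give an integral test for gauges outside the family $h_A$.
\end{rem}

\subsection{Outline of proof}
For the lower bound we use the criterion of Masur and Smillie \cite{MS}. We build a tree of subsurfaces, each differing from its parent by a parallelogram of area at most $c_n$, with $\sum c_n<\infty$. Suppose that step $n$ multiplies the length of the boundary by about $e^{s_n}$, where $s_n=bn\log\log n$. Summability of $c_n$ then costs a factor of about $\log n$ at each step, and the last step costs a further $e^{s_n/2}$. The total is $\exp((1+b/2)n\log\log n)$, at a scale $r$ where the square root in $h_A$ is about $\sqrt b\,n\log\log n$. The least value of $(1+b/2)/\sqrt b$ is $\sqrt2$, attained at $b=2$.

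Section \ref{sec:abstract} makes this computation precise, and Sections \ref{sec:paths} and \ref{sec:verify} build the tree. Slit tori, the spectral gap, and control of the distribution of the $n$th generation are also the tools of \cite{GF}. Our moves are arranged so that this distribution stays below a reference measure with no loss at all.

For the upper bound (Section \ref{sec:upper}) we partition the space of IETs into convex cells according to their words of length $n$. Graphs of words were applied to unique ergodicity by Boshernitzan \cite{Bos}. We show that along a non-uniquely ergodic IET some facet of the cell always persists for a long time. We also show that each new facet comes with a second, independent, small linear form, and that the sizes of these forms are summable. The summability is in the spirit of Trevi\~no's criterion \cite{Tre}, and the probability estimates are in the spirit of Kerckhoff's \cite{Ker}.

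\section{Background material}\label{sec:background}

We write $F\lesssim G$ or $F=O(G)$ when $F/G$ is bounded above in terms of the stratum or permutation, and $F\asymp G$ when also $G\lesssim F$. The determinant of $v,w\in\R^2$ is $v\times w$.

\subsection{Our spaces}
We allow marked points, count zeros among them, and let saddle connections join marked points. Unless stated otherwise we do not normalize area. We write $\Leb$ for Lebesgue measure in period coordinates, which is $SL_2(\R)$-invariant. Put $u_t(x,y)=(x-ty,y)$. We use the following known facts.

\begin{thm}\label{thm:known}
Consider a component of a stratum of genus at least $1$, with the area restricted to a compact subinterval of $(0,\infty)$.
\begin{enumerate}
\item $\Leb$ is finite, and the diagonal flow is ergodic on the unit area locus \cite{Masur1,Veech}.
\item The number of saddle connections of length at most $2$ is in $L^p$ for some $p>1$ \cite[\S5]{EM}.
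\item The surfaces with two non-parallel saddle connections of length at most $\epsilon$ have measure $O(\epsilon^4)$ \cite{MS}, \cite[Lemma 7.1]{EMZ}.
\item The action of $SL_2(\R)$ has a spectral gap \cite[Corollary 1.1]{AGY}. Hence there is $b>0$ such that, for smooth compactly supported $f$ on the unit area locus with its probability measure, $\|\frac1L\int_0^Lf\circ u_s\,ds-\int f\|_2=O_f(L^{-b})$.
\end{enumerate}
\end{thm}

Our gauges are doubling, so their null sets are preserved by bi-Lipschitz maps. Since $h_{A'}/h_A\to0$ for $A'<A$, a set of positive measure for $h_{A'}$ has infinite measure for $h_A$. We also use two elementary facts, obtained by subdividing and by integrating covers. Let $h$ be one of our gauges.
\begin{itemize}
\item[(S1)] If $F\subset\R^l$ is null for $h$, then $\R^k\times F$ is null for $r^kh(r)$.
\item[(S2)] If $E\subset\R^k\times\R^l$ is null for $r^kh(r)$, then $E\cap(\{y\}\times\R^l)$ is null for $h$ for almost every $y$.
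\end{itemize}

\subsection{Words and cells}\label{sec:cells}
See \cite{Veech,Yoccoz} for the standard facts used here. Fix an irreducible permutation $\pi$ on $d\ge2$ letters. For $x\in\R^d$ put $|x|=\sum x_\alpha$. The IET $T=T_\lambda$ with lengths $\lambda\in\R^d_+$ translates its interval $I_\alpha$ by $(\Omega\lambda)_\alpha$. Here $\Omega$ is an antisymmetric integer matrix whose image contains a vector with positive entries. The suspensions of these IETs form an open subset of a stratum. In period coordinates it is the product of $\R^d_+$ with an open cone in $\R^d$, and the vertical flow is a special flow over $T_\lambda$. Every surface without horizontal or vertical saddle connections is such a suspension for some $\pi$.

Call $\lambda$ \emph{irrational} if its coordinates are rationally independent. Then $T$ is minimal and has no connections \cite{Keane}. Let $L_n$ be the set of itineraries of length $n$, so that $\#L_n=(d-1)n+1$. The points with itinerary $u\in L_n$ form an interval $[u]$. Its length is $\ell_u(\lambda)$ for a unique integer linear form $\ell_u$, whose coefficients are $O(n)$. We call $\ell_u$ an \emph{edge form}. The \emph{cell} of $\lambda$ at level $n$ is the cone
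$$D_n=\{x\in\R^d:\ell_u(x)>0\text{ for all }u\in L_n\}.$$

Let $\Gamma_n$ be the directed graph with vertex set $L_{n-1}$ and edge set $L_n$, each word leading from its prefix to its suffix. It is strongly connected and has $d-1$ more edges than vertices. It is therefore a union of at most $3d$ \emph{branches}, meaning maximal paths whose interior vertices have one incoming and one outgoing edge. A \emph{flow} is a function on edges with inflow equal to outflow at each vertex. Let $\PP$ be normalized Lebesgue measure on $\{x\in\R^d_+:|x|\le1\}$.

\begin{lem}\label{lem:cells}
Let $\lambda$ be irrational.
\begin{enumerate}
\item The map $x\mapsto(\ell_u(x))_{u\in L_n}$ identifies $\R^d$ with the flows on $\Gamma_n$ and $\Z^d$ with the integer flows, and $\sum_u\ell_u(x)=|x|$. So $\overline{D_n}$ is generated by the simple cycles of $\Gamma_n$, which are $O(1)$ integer vectors $\gamma$ with $|\gamma|\le dn$.
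\item If $x\in D_n$, then $T_x$ has the same words of length $n$, and their intervals have lengths $\ell_u(x)$. So the cells of level $n$ partition the irrational points, and these partitions are nested.
\item If $\zeta_1,\dots,\zeta_k$ are linearly independent integer forms, then
$$\PP\big(|\zeta_i(x)|\le\epsilon_i\text{ for all }i\ \big|\ D_n\big)\lesssim\prod_i n\epsilon_i .$$
\end{enumerate}
\end{lem}

\begin{proof}
An integer linear identity that holds at $\lambda$ holds everywhere. So $(\ell_u(x))$ is a flow, and $x_\alpha$ is its sum over the words beginning with $\alpha$. The space of flows has dimension $d$. This proves (1).

For (2), cut $[0,|x|)$ into intervals $[u]_x$ of lengths $\ell_u(x)$, in the same order as for $\lambda$. Let $u'$ be $u$ without its first letter. At $\lambda$, the distance from an endpoint of $T[u]$ to the corresponding endpoint of $[u']$ is a sum of edge forms. The same identity holds at $x$, so $T_x[u]_x\subset[u']_x$. By induction the points of $[u]_x$ have itinerary $u$.

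For (3), choose $k$ simple cycles on which the $\zeta_i$ have nonzero, hence integer, determinant. The image of the convex body $D_n\cap\{|x|\le1\}$ under $(\zeta_1,\dots,\zeta_k)$ then has volume $\gtrsim n^{-k}$. By the Rogers--Shephard inequality \cite{RS}, a linear image of the uniform probability measure on a convex body has density $\lesssim$ the reciprocal of the volume of the image.
\end{proof}

Edge forms are constant along branches and take the values $0$ and $1$ on simple cycles. In particular they are primitive, so proportional edge forms are equal. An invariant probability measure $\mu$ defines a positive flow, so $\mu[u]=\ell_u(x^\mu)$, where $x^\mu=(\mu(I_\alpha))_\alpha$ lies in every cell of $\lambda$.

Finally, let $u\in L_m$ and $l\ge0$. Let $r_l$ be the sum of $\ell_w$ over the $w\in L_{m+l}$ in which $u$ occurs only as a prefix. This is the measure of the set of points of $[u]$ with return time greater than $l$. The interval $[u]$ splits into at most $d+2$ intervals that move rigidly until their first return \cite[Chapter 5, \S3]{CFS}. Together with disjointness of the levels of the return towers, this gives:
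\begin{itemize}
\item[(R)] The return time to $[u]$ takes at most $d+2$ values, $r_l$ is a sum of at most $d+2$ edge forms of $\Gamma_{m+l}$, and $r_l(x)\le|x|/(l+1)$ on $D_{m+l}$.
\end{itemize}

\section{Abstract setup}\label{sec:abstract}

Until the end of Section \ref{sec:verify}, put $s_n=2n\log\log n$.

\begin{prop}\label{prop:abstract}
Consider a nonzero finite measure on a set of sequences $(z_n)_{n\ge n_0-1}$ in $\R^2$, with $n_0$ large. Suppose that all the sequences have the same first two terms, both of height $1$. Suppose that, uniformly over the sequences and over $n\ge n_0$:
\begin{enumerate}
\item $z_{n+1}=x_nz_n+b_nz_{n-1}$, with $0<b_n\le n$, $\log x_n=s_n+O(n)$ and $|z_n\times z_{n+1}|\le1$;
\item if two sequences first differ at index $n+1$, then $|z_{n+1}\times z'_{n+1}|\ge e^{-n}$;
\item the sequences that agree with a given one through index $n+1$ have measure at most $\exp((1+o(1))n\log\log n)/(x_{n_0}\cdots x_n)$.
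\end{enumerate}
Then along each sequence the direction of $z_n$ converges, and the component of $z_n$ perpendicular to the limit tends to $0$. The set of limits has positive $\Hm^{h_A}$-measure for every $A>\sqrt2$.
\end{prop}

\begin{proof}
Let $y_n$ be the height of $z_n$, and let $\theta_n$ be its horizontal coordinate divided by $y_n$. By (1), $x_ny_n\le y_{n+1}\le2x_ny_n$ and $|\theta_{n+1}-\theta_n|\le1/(y_ny_{n+1})$. So $\theta_n$ has a limit $\theta$ with $|\theta-\theta_n|\le2/(y_ny_{n+1})$, which proves the first assertion.

Suppose that two sequences first differ at index $n+1$. Then $y'_{n+1}=e^{O(n)}y_{n+1}$, and (2) gives $|\theta_{n+1}-\theta'_{n+1}|\ge e^{-O(n)}y_{n+1}^{-2}$. The distances from $\theta_{n+1}$ and $\theta'_{n+1}$ to the respective limits are at most $e^{-s_{n+1}+O(n)}y_{n+1}^{-2}$, which is much smaller. Hence the limits are more than $\delta_{n+1}$ apart, where $\delta_n=e^{-C_0n}y_n^{-2}$ for a suitable constant $C_0$.

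Push the measure forward to the set of limits. Take a ball of small radius $r$ about the limit of one sequence, and choose $n$ with $\delta_{n+1}<r\le\delta_n$. Every sequence with limit in the ball agrees with this one through index $n$. Among these sequences, $z_{n+1}$ takes at most $e^{O(n)}ry_{n+1}^2$ values. By (3), the measure of the ball is at most
$$e^{(1+o(1))n\log\log n}\min\big(y_n^{-1},\,ry_{n+1}\big)\le e^{(1+o(1))n\log\log n}\Big(\frac{ry_{n+1}}{y_n}\Big)^{1/2}=r^{1/2}e^{(2+o(1))n\log\log n}.$$
On the other hand $\log(1/r)\ge2\log y_n=(2+o(1))n^2\log\log n$, so
$$\sqrt{\log\tfrac1r\,\log\log\log\tfrac1r}\ge(\sqrt2+o(1))\,n\log\log n .$$
Thus small balls have measure at most $h_A(r)$ when $A>\sqrt2$, and the mass distribution principle applies.
\end{proof}

\section{The paths we take}\label{sec:paths}

\subsection{Splittings}
In this section $X$ ranges over all surfaces, of any area, with the same genus and number of marked points as those in $\cC$.

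\begin{defin}
A \emph{splitting} of $X$ consists of a cylinder $C$, bounded by one saddle connection on each side, and an embedded open parallelogram $P\subset X\setminus C$ without marked points. The sides of $P$ are saddle connections, and two opposite sides are the two boundary components of $C$. We write $v$ for the holonomy of these two sides and $w$ for that of the other two, oriented so that $a=v\times w=\area(P)>0$.
\end{defin}

The union $\TT=C\cup P$ is a flat torus $\R^2/(\Z v+\Z v^*)$ slit along $w$, with $v\times v^*=\tau=\area(\TT)$. Gluing the two sides of $X\setminus\TT$ to each other gives a surface $Y$, of genus one less, with a distinguished saddle connection $w$. Conversely, any pair $(Y,w)$ and any $v,v^*$ with $0<a<\tau$ give a splitting.

\begin{lem}\label{lem:exists}
Some surface in $\cC$ has a splitting.
\end{lem}

\begin{proof}
By \cite[Theorem 3.1]{Fic}, every Rauzy class contains a permutation that interchanges the first and last letters and divides the other letters into consecutive blocks, each reversed in place. Choose one whose suspensions lie, up to scale, in $\cC$. Suspend it to a convex hexagon by giving the first and last letters the sides $(1,1)$ and $(1,-1)$ and making the other sides horizontal. The genus is at least $2$, so some block has at least two letters. Hence two letters occur consecutively as $\alpha\beta$ on the top and as $\beta\alpha$ on the bottom. Consider the parallelogram spanned by these two pairs of sides. The part of it spanned by the two copies of $\alpha$ is a cylinder $C$, and the two remaining triangles glue along $\beta$ to give $P$.
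\end{proof}

The periods of $Y$, together with $v$ and $v^*$, are period coordinates for $X$. Each splitting is, in a unique way, the image under $SL_2(\R)$ of one with
\begin{equation}\label{eq:normal}
w=(0,1),\qquad v=(a,0),\qquad v^*=(\alpha a,\tau/a),\qquad\alpha\in\R/\Z .
\end{equation}
Let $\nu$ be the measure on pairs $(Y,w)$ with $w=(0,1)$ for which $\Leb=dw\,d\nu$. It is invariant under the shears that fix $w$. By Theorem \ref{thm:known}(2) it is finite when the area of $Y$ is restricted to a compact interval. Lebesgue measure on splittings is the product of Haar measure with
\begin{equation}\label{eq:sigma}
d\sigma=a\,da\,d\alpha\,d\tau\,d\nu ,
\end{equation}
which we regard as a measure on splittings modulo $SL_2(\R)$. For small $c$, let $\rho_c$ be the restriction of $c^{-2}\sigma$ to $\{a\le c\}$. When the areas of $\TT$ and $Y$ are restricted to fixed compact intervals, its mass is $\asymp1$.

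We now describe two ways of passing from a splitting $\xi$ to another splitting $\xi'$ of the same surface. Throughout, $c$ is a small power of $1/2$.

\subsection{Moves in the torus}
These moves keep $\TT$ and $w$. Here we restrict to splittings for which $\TT$ and $Y$ have areas in $[1/2,3]$.

\begin{lem}\label{lem:torus}
Let $c'\in\{c,c/2\}$ and let $N$ be a positive integer. There are weights $p(\xi,\xi')\ge0$, defined for $a\le c$ and satisfying $\sum_{\xi'}p(\xi,\xi')\le1$, with the following properties.
\begin{enumerate}
\item If $p>0$, then $a'\le c'$ and $v'=(a'/a)v+xw$, where $x=l\tau/a$ for an integer $l\in[N,2N)$. Moreover $p\lesssim1/(cx)$.
\item The weights carry $\rho_c$ to a measure that is at most $\rho_{c'}$.
\item $\int(1-\sum_{\xi'}p)\,d\rho_c\lesssim N^{-1/3}$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $v'=mv+lv^*$ be primitive, with $N\le l<2N$ and $0<a'=(m+l\alpha)a\le c'$. The closed geodesics in direction $v'$ that miss the slit form a cylinder, whose complement in $\TT$ is a parallelogram. This gives a splitting $\xi'$. In the coordinates \eqref{eq:normal}, passing to $\xi'$ changes $(a,\alpha a)$ by a matrix in $SL_2(\Z)$, and shears $Y$ by an amount that does not depend on $Y$. So for each $(m,l)$ it preserves $\sigma$.

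Let $\Phi=\sum_{N\le l<2N}\varphi(l)/l\asymp N$, where $\varphi$ is Euler's function. Put $F_\vartheta(y)=y\,1_{(0,\vartheta]}(y)$ and
$$R_\vartheta(\alpha)=\frac2{\vartheta^2\Phi}\sum_{N\le l<2N}\ \sum_{\gcd(m,l)=1}F_\vartheta(m+l\alpha).$$
This function has mean $1$. The $k$th Fourier coefficient of the inner sum is $l^{-1}\widehat F_\vartheta(k/l)$ times a Ramanujan sum, which is at most $\gcd(k,l)$ in modulus. For $\vartheta\ge1/2$ we have $|\widehat F_\vartheta(y)|\lesssim\vartheta^2\min(1,1/|y|)$. So the $k$th coefficient of $R_\vartheta$, for $k\ne0$, is $\lesssim\min(1/N,1/|k|)$ times the number of divisors of $k$. By Parseval's identity, $\|R_\vartheta-1\|_2\lesssim N^{-1/3}$.

Put $p_0=2aa'/(c'^2\Phi)$. Then $\sum_{\xi'}p_0=R:=R_{c'/a}(\alpha)$. Since $v=m'v'-lv'^*$ with the same $l$, we also have $(c'/c)^2\sum_\xi p_0=R^*:=R_{c/a'}(-\alpha')$. Define $p=p_0/\max(1,R,R^*)$. Then (1) and (2) hold, and the integral in (3) is at most $2\int|R-1|\,d\rho_c+\int|R^*-1|\,d\rho_{c'}$.
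\end{proof}

\subsection{Moves in the complement}
These moves keep $C$ and $v$. Here we restrict to splittings for which $C$ and $X\setminus C$ have areas in $[1/2,3]$. Let $\cX$ be the space of such pairs $(X,C)$ with $v=(1,0)$, whether or not $P$ exists. Dividing $\Leb$ by $dv$ gives a $u_t$-invariant measure $m$ on $\cX$, which is finite by Theorem \ref{thm:known}(2). For $z\in\cX$, let $\Pi_c(z)$ be the set of $t$ such that $z$ extends to a splitting with $w=(ta,a)$ and $a\le c$.

Distinct parallelograms give values $t,t'$ at least $1/c$ apart. Indeed, suppose that $a'\le a$ and $|t-t'|a'<1$, and develop both parallelograms from their common bottom side. Then a top vertex of $P'$ lies inside $P$ or inside one of its sides, which is impossible.

So the splittings with $w=(0,a)$ and $a\le c$ form a cross-section for $u_t$, and $dm=d\sigma\,dt$ in flow boxes. By Poincar\'e recurrence the return map is defined almost everywhere, and it preserves $\rho_c$. Let $t_k(\xi)$ be the $k$th return time. The $k$th return is a splitting $\xi'$ of the same surface, with
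\begin{equation}\label{eq:return}
w'=(a'/a)w+a't_k\,v,\qquad t_k\ge k/c,\qquad\int\frac{c^2t_k}k\,d\rho_c\le m(\cX).
\end{equation}
The last inequality is Kac's formula. It is not enough for the sharp constant, and we also need a tail bound.

\begin{prop}\label{prop:tail}
There are $B\ge1$ and $b>0$ such that $\rho_c\{c^2t_k>Bk\}\lesssim c^b$ for all $k\ge1/c$.
\end{prop}

We first treat short times. Put $W=c^{-5/2}$.

\begin{lem}\label{lem:local}
There are $\kappa,b_0>0$ with the following properties.
\begin{enumerate}
\item Outside a set of $\xi$ of $\rho_c$-measure $O(c^{b_0})$, every subinterval of $[-2W,2W]$ of length $W/8$ contains at least $2\kappa c^{-1/2}$ points of $\Pi_{c/2}(\xi)$.
\item $\rho_c\{t_1\le\eta c^{-2}\}\lesssim\eta^{b_0}$ for $0<\eta<1$.
\end{enumerate}
\end{lem}

\begin{proof}
Normalize so that $v=(c,0)$ and $w=(0,a/c)$. This replaces the time $t$ by $s=c^2t$. By \eqref{eq:sigma}, the image of $\rho_c\times ds$ under $(\xi,s)\mapsto u_s(Y,w)$, for $0\le s\le1$, is at most a constant times Lebesgue measure on the pairs with $|w|\le2$. So Theorem \ref{thm:known}(2) and H\"older's inequality give, for any set $E$ of surfaces,
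\begin{equation}\label{eq:transfer}
\rho_c\{Y\in E\}\lesssim\Leb\Big(\bigcup_{0\le s\le1}u_sE\Big)^{1-1/p}.
\end{equation}

We prove (2) first. If $t_1\le\eta c^{-2}$, the right side of the next parallelogram has horizontal component in $(0,\eta]$ and height at most $1$. Follow it in $Y$ until it meets a marked point or $w$, and in the latter case continue along $w$ to a marked point. After applying $\operatorname{diag}(\eta^{-1/2},\eta^{1/2})$, this path has length $O(\eta^{1/2})$ and nonzero horizontal displacement. Tightening it gives a saddle connection of length $O(\eta^{1/2})$ that is not parallel to $w$, and $w$ is equally short. By Theorem \ref{thm:known}(3), these $Y$ lie in a set $E$ with $\Leb(\bigcup_{0\le s\le\eta}u_sE)\lesssim\eta^2$. So the union in \eqref{eq:transfer} has measure $O(\eta)$.

For (1), consider pairs consisting of an upward half-disc at a marked point of $Y$ and a downward half-disc at a marked point of $Y$. Call a pair \emph{joined} if some saddle connection leaves through the first half-disc and arrives through the second. This property is open and is preserved by $u_s$. In each of the finitely many components in which $Y$ can lie, choose a small open set $U$ of unit area surfaces on which the number of joined pairs is maximal. Shrink $U$, move it by a diagonal matrix, and include its rescalings to areas in $[1/4,3]$. We can then arrange the following for some fixed $\epsilon>0$. On each surface in $U$, each joined pair is joined by a saddle connection $w'$ of bounded length and of height in $[\epsilon,1/2]$, whose horizontal $\epsilon$-neighborhood is an embedded parallelogram without marked points.

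Put $L=c^{-1/2}$, and suppose that $u_sY\in U$ with $|s|\le3L$. Take $w'$ joining the two half-discs that contain the ends of $u_sw$. The surface $u_s(X\setminus C)$ is obtained from $u_sY$ by inserting along $u_sw$ a parallelogram of horizontal width $c$. Since $u_sw$ has length $O(L)$ and $U$ is relatively compact, $u_sw$ crosses $w'$ at most $O(L)$ times.

Pull the neighborhood of $w'$ back by the map that collapses the inserted parallelogram horizontally. The result is a disc without marked points. It is foliated by horizontal segments, one at each height, so it develops injectively into the plane. It contains the horizontal $\epsilon$-neighborhood of a broken line that runs from one boundary component of $C$ to the other and differs from a segment by $O(L)$ horizontal jumps of size $c$. Since $Lc\to0$, the disc contains a parallelogram that completes $C$ to a splitting. This parallelogram has area at most $c/2$, so it gives a point $t\in\Pi_{c/2}(\xi)$, and $c^2t=s+O(1)$.

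Each $t$ arises in this way from a set of $s$ of bounded diameter. It therefore suffices that $u_sY\in U$ for a definite proportion of $s$ in each of $O(1)$ intervals of length $L/32$ that tile $[-3L,3L]$. By Theorem \ref{thm:known}(4) and Chebyshev's inequality, this fails on a set of $Y$ whose measure is bounded by a negative power of $L$. Applying $u_s$ with $0\le s\le1$ changes the times spent in $U$ by at most $1$, so \eqref{eq:transfer} finishes the proof.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:tail}]
Call $\xi$ \emph{regular} if it satisfies the conclusion of Lemma \ref{lem:local}(1). Let
$$\cG_c=\{z\in\cX:\#(\Pi_c(z)\cap[0,W])\ge\kappa c^{-1/2}\}.$$
If $\Pi_c(z)\cap[0,W]$ contains a regular point, then $u_sz\in\cG_{c'}$ for all $|s|\le W$ and all $c'\in\{c/2,c,2c\}$. The number of irregular points in $[0,W]$ has $m$-integral $O(Wc^{2+b_0})=O(c^{b_0-1/2})$. So the points of $\cG_c$ with no regular point in $[0,W]$ have measure $O(c^{b_0})$. In particular $m(\cG_c\triangle\cG_{c/2})\lesssim c^{b_0}$. Hence the sets $\cG_c$ converge in measure to a set $\cX_0$, with $m(\cG_c\triangle\cX_0)\lesssim c^{b_0}$. Since $W\to\infty$, the set $\cX_0$ is invariant under every $u_s$, up to null sets.

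Put $S=4k/(\kappa c^2)$, so that $S\ge W$. By the invariance of $\cX_0$ and Markov's inequality, all $z\in\cG_c$ outside a set $\mathcal B$ of measure $O(c^{b_0})$ have $u_tz\in\cG_c$ for at least half of the times $t\in[0,S]$. Such $z$ satisfy
$$\#(\Pi_c(z)\cap[0,2S])\ge\frac S2\cdot\frac{\kappa c^{-1/2}}W=2k .$$

Let $\eta=c^{b_0/2}$, and let $E$ be the set of regular $\xi$ with $t_1>\eta c^{-2}$ and $t_k>3S$. For $\xi\in E$ and $0<s\le\eta c^{-2}$, the point $u_s\xi$ lies in $\cG_c$ and has fewer than $k$ points of $\Pi_c$ in $[0,2S]$. So it lies in $\mathcal B$. These orbit segments are disjoint, which gives $\eta\,\rho_c(E)\le m(\mathcal B)\lesssim c^{b_0}$. Lemma \ref{lem:local} bounds the measure of the remaining $\xi$ with $t_k>3S$.
\end{proof}

\section{Verifying the assumptions of Proposition \ref{prop:abstract}}\label{sec:verify}

\begin{prop}\label{prop:lower}
For almost every $X\in\cC$, every arc $J$ and every $A>\sqrt2$, we have $\Hm^{h_A}(\nerg(X)\cap J)=\infty$.
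\end{prop}

\begin{proof}
Choose powers of $1/2$ with
$$c_n\asymp\frac1{n\log n\,(\log\log n)^2},$$
such that $c_{n+1}=c_n$ for odd $n$ and $c_{n+1}\in\{c_n,c_n/2\}$ for even $n$. Let $n_0$ be large. Distribute $\xi_{n_0}$ according to $\rho_{c_{n_0}}$, restricted to splittings of rescaled surfaces of $\cC$ in which $C$ and $Y$ have areas in $[1,2]$. The component of $X$ depends only on $(Y,w)$. So by Lemma \ref{lem:exists} and \eqref{eq:sigma}, this measure has mass $\asymp1$.

At step $n\ge n_0$, choose $N$ uniformly among the first $n$ powers of $2$ exceeding $e^{s_n}$. If $n$ is even, move in the torus with the weights of Lemma \ref{lem:torus}, for $c=c_n$ and $c'=c_{n+1}$. The path ends with the leftover probability. Put $q_n=1$ in this case. If $n$ is odd, choose $k\in[N,2N)$ uniformly, move to the $k$th return for $c=c_n$, and put $q_n=c_n^2t_k/k$.

Each step changes the areas of $C$, $\TT$ and their complements by at most $c_n$, so these areas stay in $[1/2,3]$. By induction, the distribution of $\xi_n$ is at most $\rho_{c_n}$. Let $a_n$ be the area of its parallelogram. Call a path \emph{good} if it never ends and
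$$a_n\ge c_n/n\quad\text{and}\quad q_n\le n^2\quad\text{for all }n,\qquad\sum_n\frac{\log^+(q_n/B)}n\le1 .$$
The paths that end at step $n$ have measure $O(e^{-s_n/3})$. By \eqref{eq:sigma} and \eqref{eq:return}, each of the first two conditions fails at $n$ with measure $O(n^{-2})$. Since $\log^+(q/B)\le q^{1/2}1_{q>B}$, the Cauchy--Schwarz inequality, \eqref{eq:return} and Proposition \ref{prop:tail} show that $\log^+(q_n/B)$ has integral $O(c_n^{b/2})$. So the paths that are not good have measure tending to $0$ as $n_0\to\infty$. Fix $n_0$ so that, for a set of $\xi_{n_0}$ of positive measure, good paths have positive probability.

Fix such a $\xi_{n_0}$, normalized so that $v$ and $w$ have height $1$. Let $z_n$ be the side of $\xi_n$ that is kept at step $n$, and let $z_{n_0-1}$ be the other side of $\xi_{n_0}$. We check the assumptions of Proposition \ref{prop:abstract} for the good paths.

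Assumption (1) follows from Lemma \ref{lem:torus}(1) and \eqref{eq:return}. Indeed $b_n=a_{n+1}/a_n\le n$, and $x_n$ equals $N$ up to a power of $n$.

For (2), distinct choices of $v'$ in the torus satisfy $|v'\times v''|\ge\tau$. Distinct returns satisfy $|w'\times w''|=a'a''|t'-t''|\ge c_n/(n+1)^2$.

For (3), different values of $N$ lead to different children. In both kinds of move, the probability of a given child at step $i$ is $\lesssim q_i/(ic_ix_i)$. On a good path $\prod_{i\le n}q_i\le(eB)^n$, and
$$\prod_{n_0\le i\le n}\frac1{ic_i}=\exp((1+o(1))n\log\log n).$$

It remains to see that the limit directions are not ergodic. This is the argument of \cite[Theorem 2.1]{MS}. Let $E_n$ be the torus of $\xi_n$ if $n$ is even and its cylinder if $n$ is odd. Then $E_n$ is bounded by two saddle connections of holonomy $z_n$, and $\area(E_n\triangle E_{n+1})=a_{n+1}$ is summable. So $E_n$ converges in measure to a set $E$, and both $E$ and its complement have area at least $1/2$. The flow in the limit direction carries area across $\partial E_n$ at a rate that tends to $0$. Hence $E$ is invariant.

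The property $\Hm^{h_A}(\nerg(X))>0$ is preserved by $SL_2(\R)$ and by scaling. So there are a subset of $\cC$ of positive measure and a compact set of non-horizontal directions such that, on each surface of the subset, the nonergodic directions in this compact set have positive $\Hm^{h_A}$-measure. By Theorem \ref{thm:known}(1), for almost every $X$ and almost every $\theta$, the diagonal orbit of $X$ in direction $\theta$ visits this subset at arbitrarily large times. This gives positive measure in arbitrarily small arcs about $\theta$. Letting $A$ run through a sequence decreasing to $\sqrt2$ finishes the proof.
\end{proof}

\section{Upper bounds for Hausdorff measure}\label{sec:upper}

We return to the notation of Section \ref{sec:cells} and prove the following.

\begin{thm}\label{thm:upper}
For every irreducible $\pi$, the set of $\lambda\in\R^d_+$ for which $T_\lambda$ is not uniquely ergodic is null for the gauge $r^{d-1}h_{\sqrt2}(r)$.
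\end{thm}

Hyperplanes are null for this gauge, so we need only consider irrational $\lambda$. Regard $\phi\in\Omega\Z^d$ as a function of the letter. Let $\cN_\phi$ be the set of irrational $\lambda$ for which $T_\lambda$ has ergodic probability measures $\mu^\pm$ with $\int\phi\,d\mu^+\ge3$ and $\int\phi\,d\mu^-\le-3$. We fix such measures for each $\lambda\in\cN_\phi$.

Every irrational, non-uniquely ergodic $\lambda$ lies in some $\cN_\phi$, by an argument of Katok \cite{Kat}. If $\mu$ is a signed invariant measure with $\Omega x^\mu=0$, then $y\mapsto\mu[0,y)$ is continuous and invariant, so $\mu=0$. Thus two distinct ergodic measures have linearly independent vectors $\Omega x^\mu$. Since $\Omega$ is antisymmetric, a suitable $\phi$ exists. From now on $\phi$ is fixed, and constants may depend on it.

\subsection{Technical lemmas}
Each facet of $\overline{D_n}$ lies in the kernel of a unique edge form, which we call a \emph{wall} of $D_n$. A cell has $O(1)$ walls. If a wall of $D_n$ is written as a sum of edge forms of $\Gamma_n$, every term vanishes on the facet, so there is only one term.

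\begin{lem}\label{lem:walls}
Let $n\le N$.
\begin{enumerate}
\item If $\zeta$ is a wall of $D_n$ and of $D_N$, then it is a wall at all levels in between, and $\zeta(x)\le|x|/(N-n+1)$ on $D_N$.
\item Let $r$ be a nonzero integer form that is nonnegative on $D_n$ and at most $d+2$ on the simple cycles of $\Gamma_N$. Then there are $O(1)$ forms such that each $D_m$, $n\le m\le N$, has one of them as a wall.
\end{enumerate}
\end{lem}

\begin{proof}
The first claim of (1) holds because the cells are nested. Write $\zeta=\ell_u$ with $u\in L_n$. For $0\le i\le N-n$, the form $\zeta$ is the sum of $\ell_v$ over the $v\in L_N$ having $u$ at position $i$. So there is just one such word $v_i$, and $[v_i]=T^{-i}[u]$. For $i<i'$, the map $T^{i'-i}$ translates $[v_{i'}]$ onto $[v_i]$. Since $T$ has no periodic points, the $v_i$ are distinct. This proves (1).

For (2), a nonzero integer form that is nonnegative on $D_m$ is a positive combination of walls. Any wall that occurs takes the values $0$ and $1$ on simple cycles, so it is bounded above by the form on $D_m$. Choose in this way a wall $\zeta_1\le r$ of $D_n$. At the first level where $\zeta_i$ stops being a wall, choose a wall $\zeta_{i+1}\le\zeta_i$. The sum of the simple cycles of $\Gamma_N$ is an interior point of $D_N$. At this point the $\zeta_i$ take strictly decreasing positive integer values of size $O(1)$.
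\end{proof}

Put $n_j=\lceil e^j\rceil$. The cell \emph{at time $j$} is $D_{n_j}$, and its walls are \emph{alive} at time $j$. By Lemma \ref{lem:walls}(1), the times at which a wall is alive form a finite interval, whose first point is its time of \emph{birth}.

\begin{lem}\label{lem:cores}
There is an integer constant $B\ge2$ with the following property. Let $\zeta$ be born at a large time $j$, and put $n=n_j$. Then every word $u$ with $\ell_u=\zeta$ has a subword $v$, its \emph{core}, with $\ell_v=\zeta$ and $n/3\le|v|\le Bn/2$. The sum of $\phi$ over the letters of $v$ is $\phi_\zeta+O(1)$, where $\phi_\zeta$ depends only on $\zeta$ and $D_n$.
\end{lem}

\begin{proof}
The interval $[u]$ is an intersection of translates of the intervals $I_\alpha$, one for each letter of $u$. Let $v$ be the subword running between two letters that supply its two endpoints. Then $\ell_v=\ell_u$. The coefficient vector of $\ell_v$ is $\pm\Omega\mathbf v+O(1)$, where $\mathbf v\in\Z^d$ counts the letters of $v$.

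If $|v|\le n_{j-1}$, then $\zeta$ is nonnegative on $D_{n_{j-1}}$ and vanishes on a facet of the smaller cone $\overline{D_n}$. It is then alive at time $j-1$, a contradiction. So $|v|\ge n/3$.

Fix one such subword $v_0$ of length at most $n$. Then $\Omega\mathbf v=\pm\Omega\mathbf v_0+O(1)$, so $\langle\mathbf v,\psi\rangle=\pm\langle\mathbf v_0,\psi\rangle+O_\psi(1)$ for every $\psi$ in the image of $\Omega$. Taking $\psi$ positive shows that the sign is $+$ and that $|v|\lesssim n$. Taking $\psi=\phi$ gives the last claim.
\end{proof}

Next we define a cost at each large time $j$. Put $n=n_j$ and $k=\lfloor n/(10\|\phi\|_\infty)\rfloor$. For an edge $e$ of $\Gamma_{Bn}$, let $f(e)$ be the average of $\phi$ over its first $k$ letters. We also view $f$ as a function on the interval. It changes by $O(1/n)$ between edges that share a vertex. Call a branch \emph{steep} if $f$ varies by at least $1/(4d)$ along it.

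A connected union of branches on which $f$ varies by at least $1$ contains a steep branch. A steep branch has $\gtrsim n$ edges, so its edges satisfy
\begin{equation}\label{eq:steep}
\ell_e(x)\lesssim|x|/n\qquad\text{on }\overline{D_{Bn}}.
\end{equation}
Let $\lambda\in\cN_\phi$. Suppose that $\mu^+\{f\ge2\}\ge1/2$ and $\mu^-\{f\le-2\}\ge1/2$, as is true for large $j$ by the ergodic theorem. Then let $c_j(\lambda)$ be the largest value of $n\mu^\pm[e]$ over the edges $e$ of steep branches. Otherwise put $c_j(\lambda)=1$.

\begin{lem}\label{lem:summable}
$\sum_jc_j(\lambda)<\infty$ for every $\lambda\in\cN_\phi$.
\end{lem}

\begin{proof}
Let $\mu$ be $\mu^+$ or $\mu^-$. Let $e_1,e_2,\dots$ be the edges of a steep branch, so that $T[e_l]=[e_{l+1}]$. Suppose that $|f(e_i)-f(e_{i'})|\ge1/(4d)$ with $i<i'$. Choose an integer $q\asymp n$ such that $f$ changes by at most $1/(16d)$ over any $q$ consecutive steps. For each $l\in[i,i+q)$ there is a multiple $s\le dBn$ of $q$ with $i'-q<l+s\le i'$. Then $|f\circ T^s-f|\ge1/(8d)$ on $[e_l]$. Hence
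$$n\,\mu[e_1]\lesssim\sum_s\|f\circ T^s-f\|_{L^2(\mu)}^2,$$
where the sum has $O(1)$ terms. By the spectral theorem, each term is at most a constant times the integral of $\min(n|\vartheta|,1/(n|\vartheta|))^2$ against the spectral measure of $\phi$ on $[-1/2,1/2]$. The sum of this integrand over $n=n_j$ is bounded uniformly in $\vartheta$.
\end{proof}

\begin{lem}\label{lem:chain}
There is $M=M(d)$ with the following property. Each $\lambda\in\cN_\phi$ has a sequence of walls $\zeta_i$, born at times $t_i<t_{i+1}$, with $\zeta_i$ alive at time $t_{i+1}-1$. For every $s_*$, from some point on, any $M$ consecutive differences $t_{i+1}-t_i$ include one that is at least $s_*$.
\end{lem}

\begin{proof}
We first show that, for fixed $\Lambda$ and all large $j$, the times $j,\dots,j+\Lambda$ are covered by the lifetimes of $O(1)$ walls, with a bound independent of $\Lambda$. Apply Lemma \ref{lem:summable} at a time slightly before $j$. It gives a word $u$ of length $m\le n_j$ with $\mu^+[u]=o(1/n_j)$. By Kac's formula, some return time to $[u]$ exceeds $n_{j+\Lambda}$. By (R), the range $0\le l\le n_{j+\Lambda}$ splits into at most $d+3$ intervals, on each of which $r_l$ is a fixed nonzero form. Lemma \ref{lem:walls}(2) applies to each of them.

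Now choose the walls greedily. Let $d_i$ be the first time after the lifetime of $\zeta_i$. Among the walls alive at time $d_i$, let $\zeta_{i+1}$ be one that lives longest. Then $\zeta_{i+1}$ was not alive at time $d_{i-1}$, so $t_i\le d_{i-1}<t_{i+1}\le d_i$. No lifetime contains two of the $d_i$. So the times $j,\dots,j+\Lambda$ include only $O(1)$ of the $d_i$, and hence only $O(1)$ of the $t_i$.
\end{proof}

\subsection{The main estimate}

\begin{prop}\label{prop:key}
There is $\beta>0$ with the following property. Let $D$ be a cell at a large time $j$, let $\zeta$ be a wall born at time $j$, and let $s\ge1$ and $c>0$. Let $E\subset D$ be the union of the cells at time $j+s-1$ that have $\zeta$ as a wall and contain some $\lambda\in\cN_\phi$ with $c_j(\lambda)\le c$. Then
$$\PP(E\mid D)\lesssim e^{-s}(c+e^{-\beta s}).$$
\end{prop}

\begin{proof}
We may assume that $s$ is large. Put $n=n_j$ and $N=n_{j+s-1}$. By Lemma \ref{lem:walls}(1),
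\begin{equation}\label{eq:slab}
\zeta(x)\lesssim|x|/N\asymp e^{-s}|x|/n\qquad\text{on }E.
\end{equation}
So Lemma \ref{lem:cells}(3) settles the case $c\ge1$, and we assume $c<1$. We may condition further on the cell of level $Bn$. By symmetry we may assume that $\phi_\zeta\ge0$.

\medskip\noindent\emph{Step 1: pieces.}
Suppose that $\zeta$ is a wall at level $m\ge Bn$. Let $\Gamma'_m$ be the subgraph of $\Gamma_m$ formed by the edges with $\ell_u\ne\zeta$. These are the edges that are positive on the interior of the facet. So $\Gamma'_m$ carries a positive flow, and its components are strongly connected.

We claim that, as long as $\zeta$ remains a wall, passing to subwords gives a bijection from the components of $\Gamma'_{m+1}$ to those of $\Gamma'_m$. The vertices of $\Gamma'_{m+1}$ are the edges of $\Gamma'_m$. So it suffices to connect in $\Gamma'_{m+1}$ the edges of $\Gamma'_m$ that meet at a given vertex $p$.

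The interval $[p]$ is partitioned by the intervals $T[\alpha p]$, and also by the intervals $[p\alpha']$. The two partitions have no common interior endpoint, because $T$ has no connections. So the bipartite graph with vertices $\alpha p$ and $p\alpha'$ and edges $\alpha p\alpha'$ is connected. If $\ell_{\alpha p\alpha'}=\zeta$, then the core of this word is short enough to lie in $\alpha p$ or in $p\alpha'$, and that vertex has form $\zeta$. A vertex with form $\zeta$ is a leaf, because $\zeta$ is a wall. Thus passing to $\Gamma'_{m+1}$ only removes leaves, which proves the claim.

Call the components of $\Gamma'_{Bn}$ \emph{pieces}. By the claim, each piece determines one strongly connected component of each $\Gamma'_m$. We say that the words of that component belong to the piece.

\medskip\noindent\emph{Step 2: a second small form.}
Every piece has an edge with $f\ge-1$. Indeed, $\Gamma_{Bn}$ is strongly connected, so an edge $p\alpha$ with form $\zeta$ leaves some vertex $p$ of the piece. Since $\ell_p\neq\zeta$, the core of $p\alpha$ is not contained in $p$. So $p$ contains all of the core except its last letter. Since $\phi_\zeta\ge0$, our choice of $k$ shows that some $k$ consecutive letters of $p$ have average at least $-1$. Extending $p$ to the right within the piece gives the required edge.

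Let $\lambda\in\cN_\phi\cap E$ have $c_j(\lambda)\le c$. By \eqref{eq:slab}, the edges of $\Gamma_{Bn}$ with form $\zeta$ have total $\mu^-$-measure $O(e^{-s})$. So in some piece $\mathcal P$, the edges with $f\le-2$ have measure at least $1/(12d)$. This piece contains a steep branch. For an edge $e$ of that branch we have
\begin{equation}\label{eq:thin}
\ell_e\ne\zeta,\qquad\mu^-[e]\le c/n,\qquad\mu^-(\mathcal P)\ge1/(12d).
\end{equation}
Choosing one edge on each branch leaves $O(1)$ possibilities for $e$, and we treat each separately. It remains to pass from the smallness of $\ell_e$ at the single point $x^{\mu^-}$ to its smallness on the whole cell.

Let $Q$ be a large integer, to be chosen in Step 4. Put $R=2Q^{d+3}$ and $m_i=2BnR^i$, and let $I$ be the largest index with $m_I\le e^{s/2}n$. For $0\le i<I$, choose a word $u_i$ of length $m_i$ belonging to $\mathcal P$ with the largest number $M_i$ of occurrences of $e$. We make this choice depend only on the cell of level $m_i$. Call stage $i$ \emph{mixing} if every word of length $m_{i+1}$ belonging to $\mathcal P$ contains $u_i$.

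\medskip\noindent\emph{Step 3: some stage is mixing.}
Let stage $i$ be mixing, and write $m=m_i$. By \eqref{eq:slab} and \eqref{eq:thin}, the words of length $Rm$ belonging to $\mathcal P$ have $\mu^-$-measure at least $1/(12d)-O(e^{-s/2})$. Each contains $e$ at least $M_i$ times. So $Rm\,\mu^-[e]\gtrsim M_i$, and therefore $M_i/m\lesssim c/n$. In this step constants may depend on $R$.

Let $x\in D_N$ with $|x|\le1$, and write $x$ as a nonnegative combination of the simple cycles of $\Gamma_{Rm}$. Split it as $x^0+x^1$, where $x^0$ collects the cycles on which $\zeta$ vanishes. Counting occurrences of $e$ in words of length $m$ gives $\ell_e(x^0)\le2M_i/m$. Also $|x^1|\le dRm\,\zeta(x)\lesssim e^{-s/2}$, so \eqref{eq:steep} gives $\ell_e(x^1)\lesssim e^{-s/2}/n$. Hence
$$\ell_e(x)\lesssim(c+e^{-s/2})/n .$$
The forms $\zeta$ and $\ell_e$ are linearly independent. By \eqref{eq:slab} and Lemma \ref{lem:cells}(3), the cells with a mixing stage have conditional probability $\lesssim e^{-s}(c+e^{-s/2})$.

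\medskip\noindent\emph{Step 4: no stage is mixing.}
Condition on the cell of level $m=m_i$, and put $u=u_i$. Suppose that $\zeta$ is a wall at level $Rm$ and that stage $i$ is not mixing. In the component of $\Gamma'_{Rm}$ belonging to $\mathcal P$, follow a directed path from a word that contains $u$ to one that does not. The last word on the path that contains $u$ has it only as a prefix. So, for $l\le(R-1)m$, the form $r_l$ of $u$ does not vanish on the facet, and it is independent of $\zeta$.

By (R), for one of the values $l=m,Qm,\dots,Q^{d+2}m$ there is no return time in $(l,Ql]$. For this $l$ we have $r_l=r_{Ql}\le|x|/(Ql)$ on $D_{2Ql}$, while $r_l$ is already determined by $D_{2l}$. Apply Lemma \ref{lem:cells}(3) three times: to $\zeta$ between the levels $m$ and $2l$, to $\zeta$ and $r_l$ between $2l$ and $2Ql$, and to $\zeta$ between $2Ql$ and $Rm$. Summing over the $d+3$ values of $l$, the conditional probability is
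$$\lesssim\frac ml\cdot\frac1{Q^2}\cdot\frac{Ql}{Rm}=\frac1{QR},$$
with a constant independent of $Q$. Fix $Q$ so that this probability is at most $1/(2R)$. The probability that no stage is mixing and $\zeta$ is a wall at level $N$ is then $\lesssim(2R)^{-I}m_I/N\lesssim2^{-I}e^{-s}$. Since $I\asymp s$, the proposition follows.
\end{proof}

\subsection{The cover}
For large $t$, put $\theta=\log\log t$ and
$$Z(t)=\sqrt{t/\theta},\qquad V(t)=2\sqrt{t\theta}+2Z(t),\qquad K(t)=K_0\sqrt{t\theta}\,\log t,\qquad g(t,s)=\min(\theta+6,\beta s/2).$$
The constants $K_0$ and $s_*$ will be chosen in Lemma \ref{lem:sum}.

A \emph{record} consists of large times $t_0<\dots<t_k$ and positive integers $m_0,\dots,m_{k-1}$, such that any $M$ consecutive differences $s_i=t_{i+1}-t_i$ include one that is at least $s_*$. Its \emph{weight} and \emph{score} are
$$\mathsf w=\prod_{i<k}C_1\Big(\frac{m_i}{K(t_i)}+e^{-\beta s_i}\Big),\qquad S=\sum_{i<k}\big(g(t_i,s_i)-m_i+1\big).$$
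Each $\lambda\in\cN_\phi$ has an infinite sequence of records, each extending the last. To obtain it, take a tail of the chain of Lemma \ref{lem:chain} and put $m_i=\max(1,\lceil K(t_i)c_{t_i}(\lambda)\rceil)$. We fix the constant $C_1$ using Proposition \ref{prop:key} and the bound on the number of walls. By successive conditioning, the $\lambda$ with a given record then lie in a union of cells at time $t_k$ whose probability is at most $e^{t_0-t_k}\mathsf w$.

\begin{lem}\label{lem:sum}
One can choose $s_*$ and $K_0$ so that, for each large $t_0$, the sum of $\mathsf w\,e^{S-Z(t_k)}$ over all records starting at $t_0$ is finite.
\end{lem}

\begin{proof}
For $H>1$, put $\chi(s)=H^{-1}$ if $s<s_*$ and $\chi(s)=H^M$ otherwise. Every record satisfies $\prod\chi(s_i)\ge H^{-M}$. We have $\sum_{s\ge1}e^{Z(t)-Z(t+s)}\lesssim\sqrt{t\theta}$ and $e^\theta=\log t$. Therefore
$$\sum_{s,m\ge1}C_1\Big(\frac m{K(t)}+e^{-\beta s}\Big)e^{g(t,s)-m+1}e^{Z(t)-Z(t+s)}\chi(s)\lesssim\frac{H^M}{K_0}+\frac1H+H^Me^{-\beta s_*/2}.$$
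Choose $H$, and then $s_*$ and $K_0$, so that the left side is at most $1/2$. The records with $k$ steps then contribute at most $H^M2^{-k}$.
\end{proof}

\begin{lem}\label{lem:stop}
Let $\lambda\in\cN_\phi$, and let $S_i$ be the score of its record ending at $t_i$. Then for infinitely many $i$,
$$S_i+\tfrac12\min(s_i,\lfloor t_i^{2/3}\rfloor)\ge V(t_i).$$
\end{lem}

\begin{proof}
Suppose not, and let $i$ be large. Write $t=t_i$, $V_i=V(t_i)$ and $c=c_{t_i}(\lambda)$. Lemma \ref{lem:summable} gives $S_i\ge-O_\lambda(K(t))$, so $s_i<t^{2/3}$. Put $y_i=1-S_i/V_i$. Our assumption now says that $y_i>s_i/(2V_i)>0$. We have
$$\Delta:=V_{i+1}-V_i=\frac{s_iV_i}{2t}\big(1+O(1/\log t)\big),\qquad V_i^2\le4t(\theta+3),$$
and
$$V_{i+1}(y_{i+1}-y_i)=(1-y_i)\Delta-g(t,s_i)+m_i-1 .$$
If $g(t,s_i)=\theta+6$, then
$$g(t,s_i)\ge\frac{(\theta+6)s_i}{2y_iV_i}\ge\frac{1+2/\theta}{4y_i}\,\Delta .$$
By the inequality of arithmetic and geometric means,
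$$(1-y_i)\Delta-g(t,s_i)\le\big(1-\sqrt{1+2/\theta}\,\big)\Delta\le-\frac\Delta{2\theta}.$$
If $g(t,s_i)=\beta s_i/2$, the same upper bound holds because $\Delta=o(s_i)$. Since $m_i-1\le K(t)c$, we obtain in both cases
$$\frac{y_{i+1}}{\log t_{i+1}}\le\frac{y_i}{\log t_i}-\frac{s_i}{5t_i\log t_i\,\log\log t_i}+K_0\,c_{t_i}(\lambda).$$
The last terms are summable, while the middle terms have divergent sum. So $y_i$ becomes negative, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:upper}]
By scaling and countable additivity, it suffices to treat the $\lambda\in\cN_\phi$ with $|\lambda|\le1$ whose records start at a given $t_0$.

Let $D$ be a cell at time $t$, let $\zeta$ be one of its walls, and let $s\ge1$ and $r=e^{-2t-s}$. Let $F$ be the set of points of $D$, with $|x|\le1$, for which $\zeta$ is still alive at time $t+s-1$. We claim that $F$ can be covered by $O(r^{-d}e^{-s}\PP(D))$ balls of radius $r$. Let $\gamma^*$ be the sum of the simple cycles of $\Gamma_{n_t}$. Then $|\gamma^*|\lesssim e^t$, and all edge forms are $\asymp1$ at $\gamma^*$. The edge forms have coefficients $O(e^t)$. So translation by a suitable constant multiple of $e^tr\gamma^*$ carries the $r$-neighborhood of $F$ into $D\cap\{|x|\lesssim1\}$. If $s\ge2$, Lemma \ref{lem:walls}(1) shows that the image also lies in $\{\zeta\lesssim e^{-t-s}\}$. By Lemma \ref{lem:cells}(3), the neighborhood has volume $\lesssim e^{-s}\PP(D)$, and this bound is trivial for $s=1$. The claim follows.

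Now take a record ending at time $t$ and an integer $1\le s\le t^{2/3}$ with $S+s/2\ge V(t)$. Use the covers just constructed for all the cells of this record and all their walls. Since $s\le t^{2/3}$,
$$r^{d-1}h_{\sqrt2}(r)=r^d\exp\big(t+s/2+2\sqrt{t\theta}+o(Z(t))\big).$$
So the sum of the gauge over these balls is
$$\lesssim e^{t_0}\,\mathsf w\exp\big(-s/2+2\sqrt{t\theta}+o(Z(t))\big)\le e^{t_0}\,\mathsf w\exp\big(S-2Z(t)+o(Z(t))\big).$$
By Lemma \ref{lem:sum}, the total over all records and all $s$ is finite. By Lemma \ref{lem:stop}, each $\lambda$ under consideration lies in balls of this family with arbitrarily large $t$. The tails of the sum therefore give covers of arbitrarily small cost.
\end{proof}

\subsection{Corollaries}
Let $\mathcal E$ be the set of surfaces of any area, in a stratum of real dimension $2d$, whose vertical flow is not uniquely ergodic. The surfaces with a horizontal or vertical saddle connection lie in countably many hyperplanes in period coordinates, and the others are suspensions. So Theorem \ref{thm:upper} and (S1) show that $\mathcal E$ is null for $r^{2d-1}h_{\sqrt2}(r)$.

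\subsubsection{Proof of Theorem \ref{thm:main}}
Cover the stratum by countably many flow boxes for the rotation action. By (S2), almost every rotation orbit meets $\mathcal E$ in a set that is null for $h_{\sqrt2}$, and hence for $h_A$ with $A\le\sqrt2$. The case $A>\sqrt2$ is Proposition \ref{prop:lower}. \qed

\subsubsection{Proof of Theorem \ref{thm:stratum}}
The set $\mathcal E$ is invariant under scaling, and $D=2d-1$. So (S2) shows that $\mathcal E\cap\cC$ is null for $r^{D-1}h_{\sqrt2}(r)$. Suppose that it were null for $r^{D-1}h_A(r)$ with some $A>\sqrt2$. Then (S2), applied to rotation orbits, would contradict Theorem \ref{thm:main}. So the measure is positive, and hence infinite, for every $A>\sqrt2$. \qed

\subsubsection{Proof of Theorem \ref{thm:iet}}
The case $A\le\sqrt2$ follows from Theorem \ref{thm:upper} and (S2), again by scaling. Suppose that $\nue(\pi)$ were null for $r^{d-2}h_A(r)$ with some $A>\sqrt2$. By (S1) and (S2), almost every suspension of $\pi$ would have an arc of directions about the vertical in which the non-uniquely ergodic directions are null for $h_A$. Forgetting regular marked points preserves the measure class and changes only countably many directions. So this contradicts Theorem \ref{thm:main}. Hence the measure is positive, and therefore infinite, for every $A>\sqrt2$. \qed

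\end{document}
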